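\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
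\newcommand{\WW}{\mathcal W}
\newcommand{\YY}{\mathfrak Y}
\newcommand{\gl}{\mathfrak g}
\newcommand{\LG}{{}^LG}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\wt}{\widetilde}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title{On the Breuil--M\'ezard conjecture for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the crystalline Breuil--M\'ezard cycle identities for unramified reductive groups over $\Qp$, in all regular weights and for all residual parameters, when $p$ is odd and good. The proof is local and uniform in the group. We deduce the growth of the multiplicities of crystalline deformation rings, and results on the weights of crystalline lifts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and let $H$ be a connected reductive group scheme over $\Zp$, for example the Weil restriction of a split group along an unramified extension. Let $L$ be a large finite extension of $\Qp$, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. We write $G$ for the dual group over $\OO$, $T$ for its maximal torus, $W$ for the Weyl group, $\Lambda$ for $X_*(T)$ and $d$ for the number of positive roots. Fix an $L$-parameter $\rhobar:G_{\Qp}\to\LG(k)$ and let $R^{\square}_{\rhobar}$ be its framed deformation ring. The dimension of this ring was found by B\"ockle--Iyengar--Pa\v{s}k\={u}nas \cite{BIP} for $\GL_n$ and by Pa\v{s}k\={u}nas--Quast \cite{PQ} in general. Its crystalline quotients are much less well understood. For dominant $\mu\in\Lambda$ let $R^{\mu}_{\rhobar}$ be the quotient parameterizing crystalline lifts of Hodge type $\mu$. If $\mu$ is regular then its special fibre defines a cycle $[R^{\mu}_{\rhobar}/\varpi]$ of dimension $\dim G+d$ on $\Spec R^{\square}_{\rhobar}/\varpi$.

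The first main result says that these infinitely many cycles are governed by the representation theory of the finite group $H(\Fp)$. We write $V_\lambda$ for the Weyl module of $H$ of highest weight $\lambda$.

\begin{thm}[Corollary \ref{BM}]\label{intro1}
Suppose that $p$ is good for $G$ and that the derived group of $H$ is simply connected. Choose $\eta\in\Lambda$ with $\langle\alpha,\eta\rangle=1$ for all simple roots $\alpha$. There are unique integral cycles $\mathcal C_\sigma(\rhobar)$, indexed by the irreducible representations $\sigma$ of $H(\Fp)$ over $\overline{\mathbb F}_p$, such that
\[
[R^{\lambda+\eta}_{\rhobar}/\varpi]=\sum_\sigma\,[V_\lambda:\sigma]\;\mathcal C_\sigma(\rhobar)
\]
for every dominant $\lambda\in\Lambda$.
\end{thm}

This is the crystalline case of the conjecture of Breuil--M\'ezard \cite{BM02}, in the form given to it by Emerton--Gee \cite{EG14,EG23} for $\GL_n$ and by Feng--Le Hung \cite{FLH} for unramified groups. There is no bound on $\lambda$ and no genericity condition on $\rhobar$. An odd prime is good unless $p=3$ and $G$ has a factor of exceptional type, or $p=5$ and $G$ has a factor of type $E_8$.

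We derive Theorem \ref{intro1} from an identity which needs no hypothesis on the derived group. For $\mu$ regular dominant and $w\in W$ put $Z(w\mu)=\sgn(w)[R^{\mu}_{\rhobar}/\varpi]$, and for $\mu$ singular put $Z(\mu)=0$. The Frobenius endomorphism of $H_{\Fp}$ acts on $\Lambda$ by $p\theta$, with $\theta$ of finite order.

\begin{thm}[Theorem \ref{main}]\label{intro2}
If $p$ is good for $G$ then, for all $\mu,\nu\in\Lambda$,
\[
\sum_{\nu'\in W\nu}Z(\mu+p\theta\nu')=\sum_{\nu'\in W\nu}Z(\mu+\nu').
\]
\end{thm}

The next statement is a consequence. We write $e$ for the Hilbert--Samuel multiplicity, and $m(\lambda)$ for the minimum of $\langle\alpha,\lambda+\eta\rangle$ over the simple roots.

\begin{cor}[Corollaries \ref{restricted}, \ref{growth}]
In the setting of Theorem \ref{intro1}, suppose that $\rhobar$ has a crystalline lift of regular Hodge type $\lambda_0+\eta$.
\begin{enumerate}
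\item It has a crystalline lift of type $\lambda+\eta$ for some $p$-restricted $\lambda$.
\item There is $c>0$ such that $e(R^{\lambda+\eta}_{\rhobar}/\varpi)=(c+O(1/m(\lambda)))\dim V_\lambda$ for all dominant $\lambda$ which agree with $\lambda_0$ on $Z_H(\Fp)$. In particular, $\rhobar$ has a crystalline lift of type $\lambda+\eta$ for all such $\lambda$ with $m(\lambda)$ large.
\end{enumerate}
\end{cor}

In unbounded weight the conjecture was proved for $\GL_2(\Qp)$ through the $p$-adic Langlands correspondence, in \cite{Kis09,Pas15} and their sequels; see \cite{Mat} for some cases of $\GL_2(\QQ_{p^2})$. For general linear groups it can also be approached by patching, as in \cite{GK,LLHLM,BLHL}. Neither tool is available for a general group. The closest earlier results are local. Feng--Le Hung \cite{FLH} treat unramified groups, for small weights and sufficiently generic tame types. Bartlett \cite{Bar} proves one inequality for split groups in small crystalline weight. Pham--Yin \cite{PY} prove the equality for split groups over a field of ramification index $e$, in weights up to roughly $(p+e-1)/e$. These three papers compare deformation spaces with a fixed subscheme of an affine flag variety or Grassmannian, and the comparison requires the bound on the weight. We take from \cite{FLH,PY} the computation of limit cycles by equivariant localization. We take from \cite{Bar} the idea that a collision of modifications should yield the Weyl character formula.

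\begin{remar}
Equalities of cycles on the Emerton--Gee stack can be tested on versal rings, so Theorem \ref{intro1} also gives the corresponding identities on that stack. We do not prove that the $\mathcal C_\sigma(\rhobar)$ are effective. We also do not treat non-trivial inertial types, ramified base fields or $p=2$.
\end{remar}

\subsection{The Frobenius relation}
We describe the proof of Theorem \ref{intro2}. A Wach module is a $G$-bundle $N$ on a disc with an action of a generator $\gamma$ of the cyclotomic Galois group, together with a $\gamma$-equivariant modification from $\varphi^*N$ to $N$ at a point $q=0$. We allow a second modification along $\varphi(q)=0$, a divisor of degree $p$. Take modifications of types $\mu$ and $\theta\nu$. In characteristic $0$, undoing the Frobenius moves the second one onto the first, and we find crystalline representations of types $\mu+\nu'$. In characteristic $p$ the two divisors collide, and we find the types $\mu+p\theta\nu'$. The first step is an analogue of the partial Frobenius on Drinfeld's shtukas.

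Two ideas make this precise in all weights. The first is to let the action of $\gamma$ on $\varphi^*N$ vary freely. The resulting scheme $\St$ is an affine analogue of the Steinberg variety. The fibres of $\St$ over the space of actions can be large, but $\St$ itself is homogeneous along Schubert cells, and its dimension is always the expected one. Hence its top-dimensional cycles are detected by localization (Lemma \ref{inject}).

The second is that the stack of lattices is obtained from $\St$ by intersecting with a diagonal in a smooth scheme. This intersection need not be proper, so we use its Gysin class, which commutes with specialization. That gives a rational equivalence. Once pushed forward to $\Spec R^{\square}_{\rhobar}/\varpi$ it lives on a subscheme of dimension at most $\dim G+d$ (Proposition \ref{dim_image}), and so it becomes an equality of cycles. This bound is the only place where we need $p$ to be good.

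\subsection{Overview by section}
Section \ref{sec_chow} fixes conventions on Chow groups. In Section \ref{sec_St} we define $\St$ and prove an identity of cycles on its special fibre. In Section \ref{sec_frob} we transport it to $R^{\square}_{\rhobar}$ and prove Theorem \ref{intro2}. Section \ref{sec_weights} contains the proof of Theorem \ref{intro1} and the applications. In Appendix \ref{app} we count residual parameters, which is the input for the dimension bound.

\subsection{Notation}
Let $F/\Qp$ be a finite unramified extension splitting $H$, and put $\LG=G\rtimes\Gal(F/\Qp)$. Parameters and their lifts are continuous and compatible with the projections to $\Gal(F/\Qp)$. Let $\theta$ be the pinned automorphism of $G$ given by the geometric Frobenius. We assume that $L\supset F(\mu_{p^2})$. Enlarging $L$ is injective on cycles, and we do so when convenient.

We abbreviate $R=R^{\square}_{\rhobar}$ and $R^\mu=R^\mu_{\rhobar}$. The cyclotomic character has Hodge--Tate weight $1$. By \cite{Kis08} and \cite[\S3.3]{BG}, $R^\mu$ is the reduced $\OO$-flat quotient of $R$ whose $\overline L$-points are exactly the crystalline lifts of type $\mu$. It is zero or equidimensional of dimension $1+\dim G+\dim G/P_\mu$, where $P_\mu$ is the parabolic attached to $\mu$. For $\kappa\in\Lambda$ we put $\Alt(\kappa)=\sum_{w}\sgn(w)e^{w\kappa}\in\ZZ[\Lambda]$.

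\section{Intersection theory}\label{sec_chow}

We grade Chow groups so that $\Spec k$ has dimension $0$ and $\Spec\OO$ has dimension $1$. For a quotient of a finite type $\OO$-scheme by a smooth affine group we use the Chow groups of \cite[\S\S2, 6]{EdG}. Refined Gysin maps commute with each other, with flat pull-back and with proper push-forward \cite[Chapters 6, 20]{Ful}. This applies in particular to the specialization map $\varpi^!$, which sends an $\OO$-flat cycle $z$ to its special fibre $z_k$.

We need one pull-back which is not of finite type. Let $Y$ be projective over $R$ and let $\YY$ be a quotient stack as above. Let $f:Y\to\YY$ be formally smooth of relative dimension $m$ at every closed point of $Y$. Then $f$ is regular, by excellence. Taking preimages defines $f^*:A_j(\YY)\to A_{j+m}(Y)$, and this commutes with $\varpi^!$. (Apply \cite[Tag 0FVF]{stacks} to the spaces which approximate $\YY$, and use homotopy invariance on $Y$.)

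Let $M$ be a projective $T$-scheme over a field, with finitely many fixed points, all rational. After tensoring with the fraction field of $\mathrm{Sym}\,X^*(T)$, the group $A^T_*(M)$ has the fixed points as a basis \cite{EdG2}. If a stable subvariety is smooth at a fixed point $x$, then the coefficient of $[x]$ in its class is the inverse of the product of its tangent weights. We write $\delta$ for the product of the positive roots.

\section{The Steinberg scheme}\label{sec_St}

\subsection{Loop groups}
The ring $\OO\br{\epsilon-1}$ carries the Frobenius $\varphi(\epsilon)=\epsilon^p$ and the usual action of $\Zp^\times$. Its ring of $\mu_{p-1}$-invariants is $S=\OO\br{v}$, where $v=\sum_{a\in\mu_{p-1}}(\epsilon^a-1)$. Choose a generator $\chi$ of $1+p\Zp$ and let $\gamma(\epsilon)=\epsilon^\chi$. Put $q=v+p$ and $q'=\varphi(q)$. The zeros of $v$, $q$ and $q'$ come from the roots of unity of order $1$, $p$ and $p^2$, and $\gamma$ preserves each of these three divisors. We have
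\begin{equation}\label{basic}
\varphi(v)\equiv v^p\bmod p,\qquad \varphi(v)\in vq^{p-1}S^\times,\qquad \gamma\equiv\mathrm{id}\bmod vq.
\end{equation}

For an $\OO$-algebra $A$ let $S_A=\varprojlim_j A\otimes_{\OO}S/(vqq')^j$. If $p$ is nilpotent in $A$ then $S_A=A\br v$ and $S_A[1/qq']=A(\!(v)\!)$. Put $K(A)=G(S_A)$, and let $K(I)\subset K$ be the congruence subgroup modulo an ideal $I$. On $G$-valued points, $\varphi$ denotes the ring map $\varphi$ composed with $\theta$. Let $\Gr$ be the quotient of $A\mapsto G(S_A[1/qq'])$ by $K$. It is a Beilinson--Drinfeld Grassmannian, ind-projective over $\OO$.

Fix a faithful representation $r$ of $\LG$ and an integer $h\ge1$. Let $\LL$ consist of the loops $g$ such that $(qq')^hr(g)^{\pm1}$ is integral, and let $X=\LL/K$, a projective $\OO$-scheme. Each argument below involves finitely many cocharacters, and $h$ will be large in terms of them. Put
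\[
I=(v^{4h+1}q^{2h+1}q'),\qquad J=(qq')^{2h}I.
\]
By \eqref{basic} we have
\begin{equation}\label{IJ}
\varphi(I)\subset\varphi(q')J,\qquad g^{-1}K(J)g\subset K(I)\quad\text{for }g\in\LL.
\end{equation}
The quotients
\[
\KK=K/K(I),\qquad B=K(v)/K(I),\qquad C=K(vq)/K(J)
\]
are smooth and affine over $\OO$, with connected fibres, and $\varphi$ induces a map $B\to C$. Let $n$ be the relative dimension of $C$.

\begin{defi}
The \emph{Steinberg scheme} is the closed subscheme
\[
\St=\{(c,gK)\in C\times X:\ g^{-1}c\,\gamma(g)\in K(v)\}.
\]
The group $K$ acts on it by $u\cdot(c,gK)=(uc\gamma(u)^{-1},ugK)$.
\end{defi}

This makes sense by \eqref{basic} and \eqref{IJ}. For a $T$-invariant cycle $z$ on $\St_k$ or $\St_L$, let $\cl(z)$ be its Gysin restriction to $c=1$, viewed in the localized equivariant Chow group of $X_k$ or $X_L$.

\subsection{The special fibre}

\begin{lem}\label{inject}
We have $\dim\St_k\le n+d$, and $\cl$ is injective on cycles of dimension $n+d$.
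\end{lem}

\begin{proof}
Over $k$ the scheme $\Gr$ is the usual affine Grassmannian and $C=K(v^2)/K(J)$. Let $\kappa$ be dominant with $v^\kappa\in X_k$. The preimage in $\St_k$ of the orbit $Kv^\kappa K/K$ is a homogeneous fibre bundle over it. Since $v^{-\kappa}\gamma(v)^\kappa\in K(v)$, the fibre over $v^\kappa$ is
\[
C^\kappa=\bigl(K(v^2)\cap v^\kappa K(v)v^{-\kappa}\bigr)/K(J).
\]
This is an affine space of codimension $\sum_{\alpha>0}\max(\langle\alpha,\kappa\rangle-1,0)$ in $C$. The orbit has dimension $\sum_{\alpha>0}\langle\alpha,\kappa\rangle$. So the preimage is irreducible, of dimension
\[
n+\#\{\alpha>0:\langle\alpha,\kappa\rangle>0\}\le n+d.
\]
The components of dimension $n+d$ are therefore the closures $\Sigma_\kappa$ of these preimages, for $\kappa$ regular.

The class $\cl(\Sigma_\kappa)$ involves only fixed points in the closure of the orbit. The coefficient of $[v^\kappa]$ is the product of the normal weights of $C^\kappa$ in $C$ at $1$, divided by the product of the tangent weights of the orbit. All these weights are roots, so the coefficient is non-zero. Thus the classes $\cl(\Sigma_\kappa)$ are triangular for the dominance order, and hence linearly independent.
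\end{proof}

\subsection{The generic fibre}
Over $L$ the ring $S_A$ is the product of its completions along $v$, $q$ and $q'$. We label the corresponding factors of all our objects by $0$, $1$ and $2$. Then $\Gr_0$ is a point and $\St_L=C_0\times\St_1\times\St_2$. On loops, $\varphi(u_0,u_1,u_2)=(\varphi u_0,\varphi u_0,\varphi u_1)$.

The factors $0$ and $1$ are formal discs. In suitable coordinates $\gamma$ acts on them by multiplication by $\chi^{p-1}$ and $\chi$ respectively. We write $t$ for this coordinate on the factor $1$. The factor $2$ consists of $p$ discs, each identified with the factor $1$ by $\varphi$. On it, $\gamma$ acts by a cyclic permutation of the discs composed with $t\mapsto\chi t$.

\begin{lem}\label{lang}
\begin{enumerate}
\item The groups $B_0$, $C_0$ and $C_1$ act simply transitively on themselves by $u\cdot c=uc\gamma(u)^{-1}$.
\item The fixed scheme $\FF=\Gr_1^\gamma$ is the disjoint union of the flag varieties $\FF_\kappa=G\cdot t^\kappa\cong G/P_\kappa$, for $\kappa$ dominant. The map $\varphi$ identifies $\FF$ with $\Gr_2^\gamma$.
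\end{enumerate}
\end{lem}

\begin{proof}
Since $\chi$ is not a root of unity, $\gamma-1$ is invertible on each graded piece of the congruence filtration. This gives (1). The powers of $\chi^p$ are Zariski dense in $\mathbb G_m$. So $\gamma$ and $\gamma^p$ have the same fixed scheme in $\Gr_1$ as the loop rotation, which is well known to be $\coprod\FF_\kappa$. A $\gamma$-fixed point of $\Gr_2\cong\Gr_1^p$ is determined by its first coordinate, and that coordinate is fixed by $\gamma^p$. This gives (2).
\end{proof}

By Lemma \ref{lang}, the map $(u,y)\mapsto(u\gamma(u)^{-1},uy)$ identifies $C_1\times X_1^\gamma$ with $\St_1$. Let $\St_{1,\mu}$ be the component corresponding to $\FF_\mu$. It is smooth over $C_1$, with fibre $\FF_\mu$ over $1$.

For $\nu$ dominant, let $\St_{2,\nu}$ be the preimage in $\St_2$ of the $K_2$-orbit of $q'^{\theta\nu}$. Its fibre over that point is $(K_2\cap q'^{\theta\nu}K_2q'^{-\theta\nu})/K_2(J)$. Hence $\St_{2,\nu}$ is smooth and irreducible of dimension $\dim C_2$. Let $z_\nu$ be its closure in $\St_2$. It plays the role of the Weyl group elements in the homology of the classical Steinberg variety \cite{KL}.

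\begin{lem}\label{znu}
View $s\in T(L)$ as a constant element of $C_2$. The Gysin fibre of $z_\nu$ at $s$ equals $\sum_{\nu'\in W\nu}[q'^{\theta\nu'}]$ in $A_0^T(X_2)$.
\end{lem}

\begin{proof}
Pulling back along $T\to C_2$ gives a class in $A^T_*(T\times X_2)$, where $T$ acts trivially on the first factor. As $T$ is open in an affine space, this class is a pull-back from $X_2$. So the fibre does not depend on $s$, and we may assume that $(s^p,\chi^p)$ generates a Zariski dense subgroup of $T\times\mathbb G_m$.

The fibre of $\St_2\to C_2$ over $s$ is the fixed scheme of $s\gamma$ in $X_2$. The first coordinate embeds it in the fixed scheme of $T\times\mathbb G_m$ in $\Gr_1$. Hence it is a reduced set of points of the form $q'^{\theta\kappa}$, and $\St_2\to C_2$ is unramified at each of them. The stratum through such a point is smooth of dimension $\dim C_2$. It is therefore \'etale over $C_2$ there, and so coincides with $\St_2$ near the point. Thus $z_\nu$ contains $(s,q'^{\theta\kappa})$ exactly when $\kappa\in W\nu$, and it is \'etale over $C_2$ at these points.
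\end{proof}

\subsection{Collision}
For $\mu$ regular dominant and $\nu$ dominant, let $A_{\mu,\nu}$ be the closure in $\St$ of $C_0\times\St_{1,\mu}\times z_\nu$. It is $K$-stable, integral and $\OO$-flat, of dimension $n+d+1$. Put $A(w\mu)=\sgn(w)A_{\mu,0}$ for $w\in W$, and $A(\kappa)=0$ for $\kappa$ singular.

\begin{prop}\label{collide}
As cycles on $\St_k$, we have $(A_{\mu,\nu})_k=\sum_{\nu'\in W\nu}A(\mu+p\theta\nu')_k$.
\end{prop}

\begin{proof}
The product of the tangent weights of $\FF_\mu$ at $q^{w\mu}$ is $\sgn(w)\delta$. By Lemma \ref{znu} with $s=1$,
\[
\cl((A_{\mu,\nu})_L)=\delta^{-1}\sum_{w\in W}\sum_{\nu'\in W\nu}\sgn(w)\,[q^{w\mu}q'^{\theta\nu'}].
\]
The section $q^{w\mu}q'^{\theta\nu'}$ of $X$ specializes to $v^{w\mu+p\theta\nu'}$, and $\cl$ commutes with specialization. Writing $e^\kappa$ for $[v^\kappa]$, we obtain
\[
\cl((A_{\mu,\nu})_k)=\delta^{-1}\sum_{\nu'\in W\nu}\Alt(\mu+p\theta\nu').
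\]
The case $\nu=0$ gives $\cl(A(\kappa)_k)=\delta^{-1}\Alt(\kappa)$ for all $\kappa$. So the two sides of the assertion have the same image under $\cl$, and Lemma \ref{inject} applies.
\end{proof}

\section{The crystalline cycles are invariant under Frobenius}\label{sec_frob}

From now on $p$ is good for $G$.

\subsection{Moduli of lattices}
The method of resolving a deformation ring by a space of lattices is due to Kisin \cite{Kis08}. It was adapted to Wach modules in \cite{BV}. Let $\mathcal Y$ be the quotient of
\begin{equation}\label{pairs}
\{(b,g)\in K(v)\times\LL:\ b=g^{-1}\varphi(b)\gamma(g)\}
\end{equation}
by the following action of $K$:
\begin{equation}\label{action}
(b,g)\cdot u=(u^{-1}b\,\gamma(u),\ \varphi(u)^{-1}gu).
\end{equation}
Thus $b$ is the matrix of $\gamma$, and $g^{-1}$ the matrix of a $\theta$-twisted Frobenius, on a trivial $G$-torsor.

We replace $\mathcal Y$ by a stack of finite type. Let $\wt\St\to\St$ be the pull-back of the $\KK$-torsor $\LL/K(I)\to X$. By \eqref{IJ}, the formula $b=g^{-1}c\gamma(g)$ defines a map $\wt\St\to B$. Let $\wt Y$ be the preimage of the diagonal $\Delta$ under
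\begin{equation}\label{diag}
(c,\varphi(b)):\wt\St\to C\times C.
\end{equation}
The group $\KK$ acts on $\wt\St$ by $(c,g)\cdot u=(\varphi(u)^{-1}c\,\gamma\varphi(u),\varphi(u)^{-1}gu)$. The map \eqref{diag} is equivariant for the same twisted conjugation on both copies of $C$. Put $\YY=[\wt Y/\KK]$. Sending $(b,g)$ to $(\varphi(b),g)$ defines a map $\mathcal Y\to\YY$. The next lemma is a variant of a truncation argument in \cite{PR}.

\begin{lem}\label{trunc}
The map $\mathcal Y\to\YY$ is an equivalence on $\OO$-algebras in which $p$ is nilpotent.
\end{lem}

\begin{proof}
Let $\mathfrak n=(p,v)$. By \eqref{IJ}, for $g\in\LL$ the map $u\mapsto g^{-1}\varphi(u)g$ sends $K(I\mathfrak n^j)$ into $K(I\mathfrak n^{j+1})$. Take a point of $\wt Y$ and a representative $g$ of its coset. The map $b\mapsto g^{-1}\varphi(b)\gamma(g)$ is a contraction on the given class modulo $K(I)$, so it has a unique fixed point there. Hence the fibre of \eqref{pairs} over our point is identified with $gK(I)$. For $u_0\in K(I)$, the equation $\varphi(u)^{-1}gu=gu_0$ reads $u=g^{-1}\varphi(u)g\,u_0$. It has a unique solution $u\in K(I)$, again by contraction. So $K(I)$ acts simply transitively on the fibre.
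\end{proof}

Let $A$ be a finite local $\OO$-algebra. We apply Fontaine's tensor equivalence \cite{Fon} to the cyclotomic $\Zp$-extension. It identifies $L$-parameters over $A$, up to $G(A)$-conjugation, with $G$-torsors $D$ over $A(\!(v)\!)$ having a $\theta$-twisted Frobenius and a commuting continuous action of $\gamma$. Here the inclusion $F\subset L$ is used to trivialize the torsor of components, and the Frobenius lies over the geometric Frobenius of $F$. An object of $\mathcal Y(A)$ gives such a $D$ on inverting $v$. Continuity holds because $b\equiv1\bmod v$ makes $\gamma-1$ topologically nilpotent.

After enlarging $k$, the torsor $D(\rhobar)$ is trivial \cite[III.2.3]{Ser}. By smoothness, so are its deformations, compatibly over the Artinian quotients of $R$. Suppose that $D$ is given by a pair $(b,g)$ over $A(\!(v)\!)$, with $p$ nilpotent in $A$. A \emph{lattice} in $D$ is a point $uK$ of $\Gr$ such that $(b,g)\cdot u\in K(v)\times\LL$.

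\begin{lem}\label{Y}
There is a projective morphism $\pi:Y\to\Spec R$ which, over each Artinian quotient of $R$, classifies lattices in the universal $D$. The tautological lattice defines a map $f:Y\to\YY$, formally smooth of relative dimension $\dim G$ at all closed points.
\end{lem}

\begin{proof}
Being a lattice is a closed condition on $\Gr_A$. We check that it is bounded. Suppose $p^m=0$ in $A$, so that $\varphi(v^{p^m})=v^{p^{m+1}}$. Let $o(u)$ be the pole order of $r(u)^{\pm1}$. For a lattice, $o(\varphi u)\le o(u)+c$ with $c$ independent of $u$. Since $\varphi$ is finite free, we also have $o(\varphi u)\ge p(o(u)-p^m)$. Hence $o(u)$ is bounded.

We obtain compatible projective schemes over the Artinian quotients of $R$, polarized by a fixed ample bundle on $\Gr$. They algebraize by Grothendieck's existence theorem. So do their maps to $\YY$, by Tannaka duality \cite{HR}. By Lemma \ref{trunc}, deforming a closed point of $Y$ amounts to deforming its image in $\YY$ and lifting the framing of the associated parameter. The choices of framing form a torsor under the formal group of $G$.
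\end{proof}

\subsection{Bounding the dimension of the image}
Let $\WW\subset\Spec R$ be the image of $Y$.

\begin{prop}\label{dim_image}
We have $\dim\WW_k\le\dim G+d$.
\end{prop}

\begin{proof}
Let $\YY'\to\YY_k$ have as its fibre over $N$ the scheme of lattices in $N[1/v]$. It is projective, by the proof of Lemma \ref{Y}. Let $\ell(N)$ be the local dimension of this fibre at $N$ itself, which is a constructible function on $\YY_k$. The schemes $Y_k\times_{\YY}\YY'$ and $Y_k\times_RY_k$ are proper over $R$ and have the same formal completion, so they are isomorphic. Therefore $\ell(f(y))$ is the dimension at $y$ of the fibre of $\pi$.

Let $y$ be the generic point of an irreducible component $Y'$ of $Y_k$. By flatness, $f(y)$ is the generic point of an irreducible open substack $\mathfrak U\subset\YY_k$. We may assume that $\ell$ is constant on $\mathfrak U$. Then
\[
\dim\pi(Y')=\dim Y'-\ell=\dim G+\dim\mathfrak U-\ell.
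\]
Let $k'/k$ be a finite extension with $Q$ elements, and let $\rho$ be a parameter over $k'$. The lattices in $D(\rho)$ which belong to $\mathfrak U(k')$ lie on components of dimension at most $\ell$ of a fibre of $\YY'\to\YY_k$. So there are $O(Q^\ell)$ of them, uniformly in $\rho$ and $k'$. By Proposition \ref{count}, the sum of $|\Aut\rho|^{-1}$ over the conjugacy classes of $\rho$ is $O(Q^d)$. Hence the groupoid $\mathfrak U(k')$ has cardinality $O(Q^{d+\ell})$. The Lang--Weil estimates give $\dim\mathfrak U\le d+\ell$, as required.
\end{proof}

Let $z$ be a $K$-invariant cycle on $\St$ of dimension $n+j$. Its pull-back $\wt z$ to $\wt\St$ is $\KK$-invariant. Since $\Delta$ is a regular embedding of codimension $n$, we get a class $\Delta^!\wt z\in A_j(\YY)$. We define
\[
\Psi(z)=\pi_*f^*\Delta^!\wt z\in A_{\dim G+j}(\WW).
\]
If $z$ lies on $\St_k$, we take this class on $\WW_k$. Proposition \ref{dim_image} has two consequences. First, $\Psi$ takes $(n+d)$-dimensional cycles on $\St_k$ to actual cycles on $\WW_k$. Second, $\Psi(A_{\mu,\nu})$ is an actual cycle on $\WW$, all of whose components are $\OO$-flat. Moreover, by Section \ref{sec_chow},
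\begin{equation}\label{spec}
\Psi((A_{\mu,\nu})_k)=\Psi(A_{\mu,\nu})_k.
\end{equation}
It remains to compute $\Psi(A_{\mu,\nu})$ after inverting $p$.

\subsection{The Gysin class on the generic fibre}
By Lemma \ref{lang}(1), dividing $\wt\St_L$ by the subgroup $B_0\subset\KK_L$ amounts to imposing $b_0=1$. On this slice the equations of $\wt Y$ are
\begin{equation}\label{three}
c_0=1,\qquad c_1=1,\qquad c_2=\varphi(b_1).
\end{equation}
The first says that $g_0\in G$. The second says that $y=g_1K_1$ lies in $\FF$, and gives $b_1=g_1^{-1}\gamma(g_1)$. The third says that $\varphi(g_1)g_2K_2$ is fixed by $\gamma$, so it equals $\varphi(y')$ for a unique $y'\in\FF$. Dividing by $\KK_1\times\KK_2$, we get
\[
\YY_L=[(G\times\mathcal P)/G],
\]
where $\mathcal P\subset\FF\times\FF$ is the closed subscheme of pairs $(y,y')$ cut out by the bound $h$.

Put $a=(\Delta^!\wt A_{\mu,\nu})_L$. On its support, $y\in\FF_\mu$ and the relative position of $y$ and $y'$ is bounded by $\nu$. So $y'\in\FF_\kappa$ for $\kappa$ in a finite set which does not depend on $h$. We take $h$ so large that $\FF_\mu\times\FF_\kappa\subset\mathcal P$ for all these $\kappa$. Then
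\[
\YY_{\mu,\kappa}=[(G\times\FF_\mu\times\FF_\kappa)/G]
\]
is smooth, and it is open and closed in $\YY_L$. For $\kappa$ regular, let $m_\kappa$ be the degree of $a$ on a fibre $\{g_0\}\times\FF_\mu\times\{y'\}$ with $y'\in\FF_\kappa$.

\begin{lem}\label{mult}
We have $\sum_\kappa m_\kappa\Alt(\kappa)=\sum_{\nu'\in W\nu}\Alt(\mu+\nu')$, where $\kappa$ runs over regular dominant cocharacters.
\end{lem}

\begin{proof}
On the slice $b_0=1$, the map $c_0=g_0\gamma(g_0)^{-1}$ is smooth by Lemma \ref{lang}(1). The map $\St_{1,\mu}\to C_1$ is also smooth. So the first two equations in \eqref{three} are transversal to our cycle. After dividing by $\KK_2$ they leave $G\times\wt\FF_\mu\times z_\nu$, where $\wt\FF_\mu\to\FF_\mu$ is the $\KK_1$-torsor of elements $g_1$. The third equation is the Gysin pull-back of $z_\nu$ along
\[
\wt\FF_\mu\to C_2,\qquad g_1\mapsto\varphi(g_1^{-1}\gamma(g_1)).
\]
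This map does not involve $g_0$, and it is invariant under left translation of $g_1$ by $G$. So $a$ pulls back to $[G]\times\beta$ on $G\times\mathcal P$, where $\beta$ is a $T$-equivariant class of dimension $d$ on $\coprod_\kappa\FF_\mu\times\FF_\kappa$. Since $\dim\FF_\kappa\le d$, with equality only for regular $\kappa$, the second projection of $\beta$ is $\sum m_\kappa[\FF_\kappa]$.

We push this class into $\Gr_2$ by $\varphi$, let $T$ act there through $\theta$, and write $e^\kappa$ for $[\varphi(t^\kappa)]$. The result is $\delta^{-1}\sum m_\kappa\Alt(\kappa)$.

We compute it a second time by localizing on $\FF_\mu$. At the fixed point $g_1=t^{w\mu}$ we have $c_2=\theta(\chi^{w\mu})\in T(L)$. By Lemma \ref{znu}, the Gysin fibre of $\beta$ at this point maps to $\sum_{\nu'\in W\nu}e^{w\mu+\nu'}$. Dividing by $\sgn(w)\delta$ and summing over $w$ gives $\delta^{-1}\sum_{\nu'}\Alt(\mu+\nu')$.
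\end{proof}

\subsection{Crystalline points}
We use the following results of Berger \cite[\S\S II.1, III.4]{Ber}. A $\Zp$-representation of $G_{\Qp}$ is a lattice in a crystalline representation if and only if its $(\varphi,\Gamma)$-module is spanned by a \emph{Wach module}. This is a free $\Zp\br{\epsilon-1}$-submodule $N$ of the same rank, stable under $\Gamma=\Zp^\times$, such that $\Gamma$ acts trivially modulo $\epsilon-1$ and $\varphi^*N[1/q]\cong N[1/q]$. The Wach module is unique, is compatible with tensor products, and is exact after inverting $p$. The relative position of $N$ and $\varphi^*N$ at $q$ gives the Hodge filtration. Since $\mu_{p-1}$ acts trivially modulo $\epsilon-1$, the module $N$ descends to $\Zp\br v$.

Let $\OO'$ be the ring of integers of a finite extension $L'/L$. For a crystalline parameter over $\OO'$, these results give a $G$-torsor on the punctured spectrum of $\OO'\br v$. It extends over the closed point, because vector bundles do and $\GL(r)/\LG$ is affine. The extension is trivial by Lang's theorem. Thus a parameter $\rho$ over $\OO'$ is crystalline if and only if $D(\rho)$ comes from a pair $(b,g)$ with
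\[
b=g^{-1}\varphi(b)\gamma(g),\qquad b\in K(v),\qquad g\in G(\OO'\br v[1/q]).
\]
This pair is unique up to $K$. Its invariants $y,y'\in\FF(L')$ are equal, and they lie in $\FF_\kappa$, where $\kappa$ is the Hodge type of $\rho$.

Put $Y_{\mu,\kappa}=f^{-1}(\YY_{\mu,\kappa})$. It is a regular scheme, proper over $R[1/p]$.

\begin{lem}\label{fibre}
Let $x$ be an $L'$-point of $\Spec R[1/p]$. The fibre of $Y_{\mu,\kappa}$ over $x$ is empty unless $\rho_x$ is crystalline of type $\kappa$. In that case there is a morphism $j$ from $(\FF_\mu)_{L'}$ to this fibre, bijective on $\overline L$-points, such that $f\circ j$ is the inclusion of some $\{g_0\}\times\FF_\mu\times\{y'\}$.
\end{lem}

\begin{proof}
Let $\Gr'\subset\Gr$ be the Grassmannian of modifications along $q$ alone. It is ind-projective over $\OO$, with generic fibre $\Gr_1$. Formula \eqref{action} makes sense for $u\in G(S_A[1/q])$. On the generic fibre, the new $b$ lies in $K(v)$ exactly when $g_1u_1K_1\in\FF$. In that case the modification replaces $(g_0,y,y')$ by $(g_0,g_1u_1K_1,y')$.

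Suppose that $\rho_x$ is crystalline of type $\kappa$, with Wach module $(b,g)$. The modifications for which the new $y$ lies in $\FF_\mu$ form a copy of $\FF_\mu$ in $\Gr'_{L'}$. Its closure $\overline\FF$ is projective over $\OO'$. The modified pairs lie in $K(v)\times\LL$, because this is a closed condition which holds generically. They therefore define a map $\overline\FF\to\YY$. Modulo each power of $p$ they are lattices in $D(\rho_x)$. By formal GAGA we get a map $\overline\FF\to Y$ over $x$, compatible with $f$. Let $j$ be its generic fibre. It is injective on points, since distinct modifications are distinct lattices.

Conversely, take a point of $Y_{\mu,\kappa}$ above $x$, enlarging $L'$ if necessary. By properness and Lemma \ref{trunc} it comes from an object $(b,g)$ of $\mathcal Y(\OO')$ spanning $D(\rho_x)$, with invariants $(y,y')$. Extend $g_1^{-1}y'\in\Gr'(L')$ to a point $u\in\Gr'(\OO')$. The modified pair has invariants $(y',y')$, so its Frobenius has neither zero nor pole along $q'$. Hence it is a Wach module, and $\rho_x$ is crystalline of type $\kappa$. By uniqueness of the Wach module, our point is in the image of $j$.
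\end{proof}

\begin{prop}\label{Psi}
We have $\Psi((A_{\mu,\nu})_k)=\sum_{\nu'\in W\nu}Z(\mu+\nu')$.
\end{prop}

\begin{proof}
By Lemma \ref{fibre}, the reduced scheme $Y_{\mu,\kappa}$ maps onto $\Spec R^\kappa[1/p]$. If $\kappa$ is singular then $\dim R^\kappa\le\dim G+d$, so $Y_{\mu,\kappa}$ does not contribute to $\Psi(A_{\mu,\nu})$.

Let $\kappa$ be regular, and fix an irreducible component of $\Spec R^\kappa[1/p]$. We are in characteristic $0$ and $Y_{\mu,\kappa}$ is regular. So $\pi$ is smooth and proper over a dense regular open subset of this component. Let $x$ be a closed point of that subset. The coefficient of the component in $\pi_*f^*a$ is the degree of $f^*a$ on the fibre over $x$. This fibre is smooth, so the bijective morphism $j$ of Lemma \ref{fibre} is an isomorphism. On the smooth stack $\YY_{\mu,\kappa}$ the class $a$ is a cohomology class, and such classes pull back functorially. The degree is therefore that of $(f\circ j)^*a$, which is $m_\kappa$.

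Thus $\Psi(A_{\mu,\nu})=\sum m_\kappa[R^\kappa]$. By \eqref{spec} we get $\Psi((A_{\mu,\nu})_k)=\sum m_\kappa Z(\kappa)$. Since $Z$ is alternating under $W$, Lemma \ref{mult} gives the assertion.
\end{proof}

\begin{thm}\label{main}
For all $\mu,\nu\in\Lambda$ we have $\sum_{\nu'\in W\nu}Z(\mu+p\theta\nu')=\sum_{\nu'\in W\nu}Z(\mu+\nu')$.
\end{thm}

\begin{proof}
Both sides are alternating in $\mu$, so we may assume that $\mu$ is regular dominant. We may also take $\nu$ dominant. Choose one $h$ which is large enough for $(\mu,\nu)$ and for the pairs $(\kappa,0)$ occurring in Proposition \ref{collide}, and apply $\Psi$ to that proposition. By Proposition \ref{Psi}, the left side gives $\sum Z(\mu+\nu')$. By the same proposition with $\nu=0$ we have $\Psi(A(\kappa)_k)=Z(\kappa)$, so the right side gives $\sum Z(\mu+p\theta\nu')$.
\end{proof}

\section{Serre weights and multiplicities}\label{sec_weights}

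Assume now that the derived group of $H$ is simply connected, and fix $\eta$ as in Theorem \ref{intro1}. The Grothendieck ring of $H_{\overline{\mathbb F}_p}$ is $\ZZ[\Lambda]^W$. Twisting by the Frobenius endomorphism acts on it by $\phi(e^\nu)=e^{p\theta\nu}$. Let $\mathfrak a$ be the ideal generated by the elements $\phi(\xi)-\xi$. The following lemma is standard.

\begin{lem}\label{K0}
Restriction identifies $\ZZ[\Lambda]^W/\mathfrak a$ with the Grothendieck group of $\overline{\mathbb F}_p[H(\Fp)]$. This group is spanned by the $V_\lambda$ with $\lambda$ $p$-restricted.
\end{lem}

\begin{proof}
Restriction kills $\mathfrak a$. Let $L_\lambda$ be the simple module of highest weight $\lambda$, and call $\sum_{\alpha>0}\langle\alpha,\lambda\rangle$ the height of $\lambda$. Write a dominant $\lambda$ as $\lambda'+p\theta\lambda''$, with $\lambda'$ restricted and $\lambda''$ dominant. Steinberg's tensor product theorem gives $L_\lambda\equiv L_{\lambda'}\otimes L_{\lambda''}$ modulo $\mathfrak a$. If $\lambda$ is not restricted, all constituents on the right have smaller height. So the restricted $L_\lambda$ span the quotient. By the same induction, so do the restricted $V_\lambda$.

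Let $\Lambda^0$ be the group of characters of $H$. The class of $L_\lambda$ depends only on $\lambda$ modulo $(p\theta-1)\Lambda^0$. The restricted $L_\lambda$, taken modulo this subgroup, restrict to a complete set of pairwise distinct simple $H(\Fp)$-modules \cite[\S9.2]{GHS}. Hence they form a basis on both sides.
\end{proof}

\begin{cor}\label{BM}
There are unique cycles $\mathcal C_\sigma(\rhobar)$ with $[R^{\lambda+\eta}/\varpi]=\sum_\sigma[V_\lambda:\sigma]\,\mathcal C_\sigma(\rhobar)$ for all dominant $\lambda$.
\end{cor}

\begin{proof}
Extend $Z$ linearly to $\ZZ[\Lambda]$, and put $\mathcal C(\xi)=Z(e^\eta\xi)$ for $\xi\in\ZZ[\Lambda]^W$. By Weyl's character formula, $e^\eta\ch V_\lambda$ and $e^{\lambda+\eta}$ have the same alternating sum over $W$. As $Z$ is alternating and groups of cycles are torsion free, we get $\mathcal C(\ch V_\lambda)=[R^{\lambda+\eta}/\varpi]$.

Theorem \ref{main} says that $Z$ kills $e^\mu(\phi(\xi)-\xi)$ for every $\mu$ and every orbit sum $\xi$. So $\mathcal C$ kills $\mathfrak a$. By Lemma \ref{K0} it factors through the Grothendieck group of $H(\Fp)$, and we set $\mathcal C_\sigma(\rhobar)=\mathcal C(\sigma)$. Uniqueness holds because the $V_\lambda$ span that group.
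\end{proof}

\begin{cor}\label{restricted}
If $\rhobar$ has a crystalline lift of regular Hodge type, then it has one of type $\lambda+\eta$ with $\lambda$ $p$-restricted.
\end{cor}

\begin{proof}
Otherwise $\mathcal C$ vanishes on a spanning set, by Lemma \ref{K0}. Then $R^{\lambda+\eta}=0$ for every dominant $\lambda$.
\end{proof}

\begin{cor}\label{growth}
For each character $\psi$ of $Z_H(\Fp)$ there is a constant $c_\psi$ such that
\[
e(R^{\lambda+\eta}/\varpi)=\bigl(c_\psi+O(1/m(\lambda))\bigr)\dim V_\lambda
\]
for all dominant $\lambda$ restricting to $\psi$. If $R^{\lambda_0+\eta}\ne0$ for one such $\lambda_0$, then $c_\psi>0$.
\end{cor}

\begin{proof}
The function $e\circ\mathcal C$ is additive on representations of $H(\Fp)$. So it has the form $V\mapsto\sum_sc_s\ch V(s)$, where $s$ runs over the semisimple classes and $\ch V(s)$ is the Brauer character. The central classes contribute $c_\psi\dim V_\lambda$, for a constant $c_\psi$. For non-central $s$, Weyl's formula bounds $|\ch V_\lambda(s)|$ by a constant times a sum of proper subproducts of $\prod_{\alpha>0}\langle\alpha,\lambda+\eta\rangle$. This is $O(\dim V_\lambda/m(\lambda))$, which proves the first assertion.

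For the second, let $U$ be the sum of the trivial and adjoint representations in characteristic $0$. The representation $U^{\otimes j}$ has polynomially many distinct constituents, each of polynomial dimension in $j$. So the trivial representation occurs in $U^{\otimes2j}$ at least $(\dim U)^{2j}j^{-b}$ times, for some $b$ and all $j\ge2$. Since $e\circ\mathcal C$ is non-negative on Weyl modules,
\[
\sum_sc_s\ch V_{\lambda_0}(s)\ch U(s)^{2j}\ \ge\ (\dim U)^{2j}j^{-b}.
\]
For non-central $s$ we have $|\ch U(s)|<\dim U$. Letting $j\to\infty$ shows that the central contribution $c_\psi\dim V_{\lambda_0}$ is positive.
\end{proof}

\appendix
\section{Counting residual parameters}\label{app}

\begin{prop}\label{count}
Let $p$ be good for $G$. For finite extensions $k'/k$ with $Q$ elements, the number of $L$-parameters $G_{\Qp}\to\LG(k')$ is $O(Q^{\dim G+d})$.
\end{prop}

This amounts to a bound on the dimension of the reduced Emerton--Gee stack, which is due to \cite{EG23} for $\GL_n$ and to \cite{Lin} for classical groups. We give a uniform proof. As in \cite[\S3.2]{BIP}, we reduce to a parabolic and bound tangent spaces. A good choice of the parabolic controls the contribution of $H^2$.

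All groups here are over fields of characteristic $p$. For a rational cocharacter $\lambda$, let $\gl_j$ be its weight spaces in the Lie algebra, and define $\gl_{\ge j}$, $\gl_{[i,j)}$ and so on in the obvious way. Let $P$ be the parabolic with Lie algebra $\gl_{\ge0}$. For $j>0$, let $U_{\ge j}\subset P$ be the normal subgroup with Lie algebra $\gl_{\ge j}$.

Let $G'$ be obtained from the adjoint group of $G$ by replacing each factor $\mathrm{PGL}_m$ with $\GL_m$. It has the same root spaces as $G$. Since $p$ is good, $\gl'$ has a non-degenerate invariant form and finitely many nilpotent orbits \cite[\S2]{Jan}. Moreover, centralizers in $G'$ of tuples in $\gl'$ are smooth \cite[Theorem 1.2]{BMRT}.

\begin{lem}\label{kempf}
Let $\rho$ be a parameter over $k'$, and let $\Pi$ be the image of wild inertia. After conjugation by $G(k')$, there is $\lambda$ in a finite subset of $\Lambda\otimes\QQ$, independent of $k'$, with the following properties.
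\begin{enumerate}
\item $\Pi\subset U_{\ge1}$, and $\rho$ normalizes $P$ and all the $U_{\ge j}$.
\item Every $\Pi$-invariant linear form on $\gl_{\ge1}$ vanishes on $\gl_{\ge2}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\Pi$ is trivial, take $\lambda=0$. In general the $p$-group $\Pi$ lies in the unipotent radical of a Borel subgroup, so $\Pi\subset U_{\ge1}$ for some $\lambda$. Choose such a $\lambda$ of minimal length, for a norm invariant under $W$ and $\theta$. We apply Kempf's theorem \cite{Kem} to the tuple $(r(u)-1)_{u\in\Pi}$. It shows that $\lambda$ can be taken over $k'$, and that $P$ and the $U_{\ge j}$ do not depend on the choice. Since $\rho$ normalizes $\Pi$, this gives (1). Conjugate $\lambda$ into $T$. It is then the shortest vector in a polyhedron defined by some of the weights of $\End(r)$, so there are finitely many possibilities.

Let $x_u\in\gl_1$ be the leading term of $u\in\Pi$. By \cite[Proposition 1.9]{RR}, $\lambda$ is also optimal for the tuple $(x_u)$. So the centralizer of this tuple lies in $P$. By smoothness, no non-zero element of $\gl'_{-j}$ with $j>0$ commutes with all the $x_u$. Dually, $\sum_u[x_u,\gl_{j-1}]=\gl_j$ for $j\ge2$. For $y\in\gl_{j-1}$ we have $(\mathrm{Ad}\,u-1)y\equiv[x_u,y]$ modulo $\gl_{>j}$. Now (2) follows by descending induction on $j$.
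\end{proof}

Put $\overline P=P/U_{\ge1}$. It acts on $\gl_{[1,2)}=\gl_{\ge1}/\gl_{\ge2}$.

\begin{lem}\label{modality}
Let $s\in T$, let $M$ be its centralizer in $\overline P$, and let $E$ be an eigenspace of $s$ in $\gl_{[1,2)}^*$. If $\Sigma\subset E$ is an irreducible subvariety and $y\in\Sigma$ is general, then
\[
\dim\Sigma\le\dim M\!\cdot\!y+\dim\gl_{(0,1)}.
\]
\end{lem}

\begin{proof}
The invariant form identifies $\gl_{[1,2)}^*$ with $\gl'_{>-2}/\gl'_{>-1}$, and so with the subspace $\gl'_{(-2,-1]}$ of nilpotent elements. A dense open subset of $\Sigma$ lies in one nilpotent orbit. The orbit map is separable, so $T_y\Sigma\subset[\gl',y]\cap E$.

Project onto $E$ along the other weight spaces of $T$. The only weight vectors $z\in\gl'$ for which $[z,y]$ can have non-zero projection are those fixed by $s$ and of $\lambda$-weight in $(-1,1)$. Those of weight in $[0,1)$ give vectors tangent to $M\cdot y$. The others span a space of dimension at most $\dim\gl_{(-1,0)}=\dim\gl_{(0,1)}$.
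\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Fix $\lambda$, and let $\wt P$ be the normalizer in $\LG$ of $P$ and all the $U_{\ge j}$. It suffices to show that $O(Q^{\dim P+d})$ parameters satisfy (1) and (2) of Lemma \ref{kempf}, because $G/P$ has $O(Q^{\dim G/P})$ points. Such a $\rho$ induces a tame homomorphism $\rho_1$ to $(\wt P/U_{\ge1})(k')$. Put
\[
\ell(\rho_1)=\dim H^0\bigl(G_{\Qp},\gl_{[1,2)}^*(1)\bigr).
\]

We first count the lifts of a given $\rho_1$. Fix one lift and finitely many topological generators of $G_{\Qp}$. The other lifts correspond to cocycles with values in $U_{\ge1}$, and these are the points of a closed subscheme of a power of $U_{\ge1}$. Give the coordinate of a root $\alpha$ the degree $\langle\alpha,\lambda\rangle$. In any word in conjugates of the variables, the $\alpha$-coordinate then has degree at most $\langle\alpha,\lambda\rangle$. So this subscheme is defined by equations of degree bounded independently of $k'$ and $\rho_1$.

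Its tangent space at $\rho$ is $Z^1(G_{\Qp},\gl_{\ge1})$. By the Euler characteristic formula, this has dimension $2\dim\gl_{\ge1}+\dim H^2(G_{\Qp},\gl_{\ge1})$. If $\rho$ satisfies (2), then Tate duality shows that the last term equals $\ell(\rho_1)$. By B\'ezout's inequality, $\rho_1$ has $O(Q^{2\dim\gl_{\ge1}+\ell(\rho_1)})$ lifts satisfying (2).

Next, $\sum_{\rho_1}Q^{\ell(\rho_1)}$ is the number of pairs $(\rho_1,y)$ with $y\in\gl_{[1,2)}^*(1)$ invariant. Let $s$ be the image under $\rho_1$ of a generator of tame inertia. Let $\Phi$ be the image of a Frobenius element on which the mod $p$ cyclotomic character is trivial. Then $\Phi s\Phi^{-1}=s^p$ and $\Phi y=y$, and $y$ lies in the eigenspace $E$ of $s$ for a fixed eigenvalue. The element $s\in\overline P$ is semisimple and conjugate to $s^p$ in $\wt P/U_{\ge1}$. So its order is bounded, and it lies in one of finitely many geometric conjugacy classes.

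For given $s$, with centralizer $M$, and given $y\in E$, the possible $\Phi$ form a coset of the stabilizer of $y$ in $M$, or the empty set. By Lemma \ref{modality}, the pairs $(\Phi,y)$ form a variety of dimension at most $\dim M+\dim\gl_{(0,1)}$. Hence the triples $(s,\Phi,y)$ lie in a fixed variety of dimension at most $\dim\overline P+\dim\gl_{(0,1)}$.

Altogether the exponent of $Q$ is at most
\[
\dim\overline P+\dim\gl_{(0,1)}+2\dim\gl_{\ge1}=\dim P+\dim\gl_{>0}\le\dim P+d.\qedhere
\]
\end{proof}

\end{document}
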